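\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\S}{\mathbb{S}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\spinc}{\mathrm{spin}^c}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coroll}[theorem]{Corollary}

\begin{document}

\title[Surgery and classification for positive $Q$-curvatures]{Surgery and classification results for closed manifolds with positive $Q$-curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
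Given $n,m\in\N$ such that $n>2m\ge4$, we ask which closed $n$-manifolds carry a metric whose $Q$-curvatures of orders $2,4,\dotsc,2m$ are all positive. For $m=2$, this is the setting of the maximum principle and existence theorem of Gursky and Malchiodi. We prove that the condition is preserved by surgeries of codimension at least $2m$. This holds in all dimensions if $m\in\{2,3\}$ and in all sufficiently large dimensions if $m\ge4$. We then obtain a $Q$-curvature counterpart of the classification theorem of Gromov, Lawson, and Stolz. Namely, a closed simply connected manifold of dimension $n\ge5$ with torsion-free second homology carries a metric with positive scalar curvature and constant positive fourth-order $Q$-curvature if and only if it is non-spin or its $\alpha$-invariant vanishes. It also follows from the surgery theorem that, in every dimension $n\ge5$, the hypothesis of Gursky and Malchiodi puts no restriction on the fundamental group.
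\end{abstract}

\maketitle

\section{Introduction and main results}\label{Sec1}

Let $(M,g)$ be a Riemannian manifold of dimension $n\ge3$. For $k\in\N$ with $2k<n$, let $P_g^{(2k)}$ be the conformally covariant operator with leading part $(-\Delta_g)^k$ constructed by Graham, Jenne, Mason, and Sparling~\cite{GJMS}, and let
$$Q_g^{(2k)}:=\frac{2}{n-2k}\,P_g^{(2k)}1$$
be Branson's $Q$-curvature of order $2k$~\cite{B}. If $R_g$ denotes the scalar curvature, then $Q_g^{(2)}=R_g/(2(n-1))$ and
\begin{equation}\label{Q4}
Q_g^{(4)}=-\frac{\Delta_gR_g}{2(n-1)}-\frac{2\,|\Ric_g|^2}{(n-2)^2}+\frac{n^3-4n^2+16n-16}{8(n-1)^2(n-2)^2}\,R_g^2.
\end{equation}
Given $m\in\N$ with $2m<n$, we consider the condition
\begin{itemize}
\item[(P$_m$)] $Q_g^{(2k)}>0$ in $M$ for every $k\in\{1,\dotsc,m\}$.
\end{itemize}

\smallskip
Much of the theory of the fourth-order $Q$-curvature in dimensions $n\ge5$ rests on (P$_2$). On a closed manifold, Gursky and Malchiodi~\cite{GM} proved that under this condition, $P_g^{(4)}$ is a positive operator with a positive Green's function, and $g$ is conformal to a metric with positive scalar curvature and $Q^{(4)}\equiv1$. Hang and Yang~\cite{HY}, Gursky, Hang, and Lin~\cite{GHL}, and Li~\cite{Li} then related (P$_2$) to conformally invariant conditions. For higher orders and conformally Euclidean metrics, Li and Xu~\cite{LX} and Li, Wei, and Xu~\cite{LWX} conjectured that, under mild assumptions at infinity, the positivity of $Q_g^{(2m)}$ alone implies the positivity of all lower-order $Q$-curvatures. V\'etois and Zeitler~\cite{VZ} found that this fails for $Q_g^{(6)}$ in large dimensions (see also Liu, Sun, and Zhang~\cite{LSZ}). The lower-order conditions in (P$_m$) are therefore not redundant, even on the sphere.

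\smallskip
In this article, we study the topological question which underlies these works: which closed manifolds carry a metric satisfying (P$_m$)? For $m=1$, the basic tool is the theorem of Gromov and Lawson~\cite{GL} and Schoen and Yau~\cite{SY} on surgeries of codimension at least $3$. It led to a complete answer for simply connected manifolds of dimension $n\ge5$, by Gromov and Lawson~\cite{GL} and Stolz~\cite{S1}. For $m=2$, the constructions that we know of are Einstein metrics and products, the connected sums of Lin~\cite{Lin}, and the Riemannian submersions of Bettiol, Piccione, and Sire~\cite{BPS}. The terms $-\Delta_gR_g$ and $-|\Ric_g|^2$ in \eqref{Q4} are both of leading order on a surgery neck, and a lower bound on the scalar curvature controls neither of them.

\smallskip
Recall that a surgery of codimension $q+1$ replaces an embedded copy of $\S^d\times D^{q+1}$ with $D^{d+1}\times\S^q$, where $n=d+q+1$. Our first result is the following:

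\begin{theorem}\label{Th1}
For every $m\ge2$, there exists an integer $n_m>2m$, with $n_2=5$ and $n_3=7$, such that the following holds. Let $(M,g)$ be a closed manifold of dimension $n\ge n_m$ satisfying {\rm(P$_m$)}, and let $M'$ be obtained from $M$ by a surgery of codimension at least $2m$. Then $M'$ carries a metric which satisfies {\rm(P$_m$)} and coincides with $g$ outside an arbitrarily small neighborhood of the surgery sphere.
\end{theorem}

\begin{coroll}\label{Cor}
For every $m\ge2$ and $n\ge n_m$, every finitely presented group is the fundamental group of a closed $n$-manifold satisfying {\rm(P$_m$)}.
\end{coroll}

For $m=2$, the bound $n\ge5$ is optimal. Indeed, by a theorem of Chang, Gursky, and Yang~\cite{CGY}, a closed four-manifold with positive scalar curvature and positive $Q$-curvature has finite fundamental group.

\smallskip
For a closed spin $n$-manifold $M$, let $\alpha(M)\in KO_n(\mathrm{pt})$ be the index of its Dirac operator. Our main result is the following classification:

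\begin{theorem}\label{Th2}
Let $M$ be a closed simply connected manifold of dimension $n\ge5$ such that $H_2(M;\Z)$ is torsion-free. Then the following are equivalent:
\begin{itemize}
\item[(i)] $M$ carries a metric $g$ with $R_g>0$ and $Q_g^{(4)}>0$.
\item[(ii)] $M$ carries a metric $g$ with $R_g>0$ and $Q_g^{(4)}\equiv1$.
\item[(iii)] $M$ carries a metric $g$ with $R_g>0$.
\item[(iv)] Either $M$ is not spin, or $M$ is spin and $\alpha(M)=0$.
\end{itemize}
\end{theorem}

Theorem~\ref{Th2} applies to all $2$-connected manifolds, in particular to exotic spheres, and to all smooth projective complete intersections of complex dimension at least $3$. Condition (iv) is automatic when $n\equiv3,5,6,7\pmod 8$.

\smallskip
In Section~\ref{Sec2}, we compute the $Q$-curvatures of a family of cones which joins the Euclidean space to a cylinder. We use these cones as surgery necks in Section~\ref{Sec3}, where we prove Theorem~\ref{Th1} and Corollary~\ref{Cor}. Theorem~\ref{Th2} is proved in Section~\ref{Sec4}. Let us comment on the hypotheses. In codimension $2m-1$, the cones close to the Euclidean space have $Q^{(2m)}<0$ (take $\beta=0$ in \eqref{lin} below), so our construction stops exactly at codimension $2m$. In particular, for $m=2$, we cannot use the surgeries of codimension $3$ on which the results of~\cite{GL,S1} depend. We compensate for this by working with bordism groups which keep track of $H_2(M;\Z)$. We show that the relevant groups are generated by bundles with positive Einstein fibers of dimension at least $3$. This is where $H_2(M;\Z)$ is assumed to be torsion-free, and we do not know whether this assumption can be removed. Nor do we know whether one can take $n_m=2m+1$ for $m\ge4$. Finally, we make no claim about constant $Q$-curvatures of order at least $6$, for which the maximum principle can fail, as shown by Gong, Li, and Wei~\cite{GLW}.

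\smallskip
We end this introduction with the earlier ideas on which we build. Our cones are conformal to the model spaces used by Ammann, Dahl, and Humbert~\cite{ADH} for the Yamabe invariant. The slow bending of the neck goes back to~\cite{GL} and was put in a general form by Hoelzel~\cite{H}, for pointwise conditions on the curvature tensor. The latter do not include (P$_m$), which involves derivatives of the curvature. Shrinking the fibers of a submersion to control the $Q$-curvature is an idea from~\cite{BPS}. For other curvature conditions, surgeries of codimension at least $4$ were applied to $2$-connected manifolds by Botvinnik and Labbi~\cite{BL}. In Section~\ref{Sec4}, we rely on the work of Stolz~\cite{S1,S2} and Kreck and Stolz~\cite{KS} on $\HP^2$-bundles. The use of $\CP^2$-bundles as their spin$^c$ analogues is due to Botvinnik and Rosenberg~\cite{BR}, and Lemma~\ref{Lem2} below is a variant of their idea.

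\section{The $Q$-curvatures of cones}\label{Sec2}

Let $n=d+q+1$, where $d\ge0$ and $q\ge3$. For $\kappa\in(0,1]$, we define on $\R^d\times(0,\infty)\times\S^q$ the metrics
$$g_\kappa:=|dy|^2+dr^2+\kappa^2r^2g_{\S^q}\quad\text{and}\quad g_{\rm cyl}:=|dy|^2+dr^2+g_{\S^q}.$$
The metric $g_1$ is flat, and $g_\kappa$ converges to $g_{\rm cyl}$ around $r=1/\kappa$ as $\kappa\to0$. In this section, we prove the following:

\begin{proposition}\label{Pr1}
For every $m\ge2$, there exists $n_m>2m$, with $n_2=5$ and $n_3=7$, such that if $n\ge n_m$ and $q\ge2m-1$, then $g_{\rm cyl}$ and all the metrics $g_\kappa$ with $0<\kappa<1$ satisfy {\rm(P$_m$)}.
\end{proposition}

\begin{proof}
We write $g=g_\kappa$ and
$$\varepsilon:=q(q-1)(\kappa^{-2}-1)>0.$$
The Ricci tensor of $g$ has the eigenvalue $\varepsilon/(qr^2)$ in the $q$ spherical directions and vanishes in the others. Hence $R_g=\varepsilon r^{-2}$. We also have
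\begin{equation}\label{Lap}
-\Delta_gr^{-s}=s(q-1-s)\,r^{-s-2}\quad\forall s\in\R.
\end{equation}
By homogeneity, $r^{2k}Q_g^{(2k)}$ is a constant. Since $\varepsilon\kappa^2\to q(q-1)$ as $\kappa\to0$, it suffices to prove, for $1\le k\le m$, that
\begin{equation}\label{goal}
r^{2k}Q_g^{(2k)}>0\quad\forall\varepsilon>0\qquad\text{and}\qquad\liminf_{\varepsilon\to\infty}\varepsilon^{-k}r^{2k}Q_g^{(2k)}>0.
\end{equation}
This is clear for $k=1$. For $k=2$, \eqref{Q4} and \eqref{Lap} give
$$r^4Q_g^{(4)}=\frac{q-3}{n-1}\,\varepsilon+\gamma_{n,q}\,\varepsilon^2,\quad\text{where}\quad\gamma_{n,q}:=\frac{n^3-4n^2+16n-16}{8(n-1)^2(n-2)^2}-\frac{2}{q(n-2)^2}.$$
For $q\ge3$ and $n\ge5$, we have
\begin{equation}\label{gamma}
\gamma_{n,q}\ge\gamma_{n,3}=\frac{(n-4)^2(3n-4)}{24(n-1)^2(n-2)^2}>0.
\end{equation}
This settles the case $m=2$. From now on, we assume that $m\ge3$ and $n>2m$.

\smallskip\noindent
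{\it The ambient recursion.} We use the definition of $P_g^{(2k)}$ through the ambient metric (see~\cite[Chapter~3]{FG} and~\cite[Section~3]{GJMS}). This metric is given by a formal family of metrics $G=G(\rho)$ with $G(0)=g$. Let $\ell:=\frac12\ln(\det G/\det g)$, and let primes denote derivatives in $\rho$. Modulo $\rho^{m-1}$, we have
\begin{equation}\label{FG}
\begin{gathered}
\rho G''-\rho G'G^{-1}G'+\rho\ell'G'-\tfrac{n-2}{2}G'-\ell'G+\Ric_G=0,\\
\ell''=-\tfrac14\tr\big((G^{-1}G')^2\big).
\end{gathered}
\end{equation}
Moreover, if $k\le m$, $\psi=1+O(\rho)$, and
\begin{equation}\label{GJ}
-2\rho\psi''+(2k-2-2\rho\ell')\psi'+\Delta_G\psi-\tfrac{n-2k}{2}\ell'\psi=-\Psi\rho^{k-1}+O(\rho^k),
\end{equation}
then $P_g^{(2k)}1=\Psi\prod_{j=1}^{k-1}2j(k-j)$.

We fix a constant $\Lambda>0$, to be chosen later, and we set $\tau:=\Lambda\rho/r^2$ and $\theta:=\varepsilon/\Lambda$. By naturality with respect to the isometries and dilations of $g$,
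$$G=e^{2a}|dy|^2+e^{2b}dr^2+e^{2z}\kappa^2r^2g_{\S^q}\quad\text{and}\quad\ell=da+b+qz,$$
where $a$, $b$, and $z$ are power series in $\tau$ without constant term. (If $d=0$, then all terms involving $a$ are to be ignored.) We write $v_j$ for the coefficient of $\tau^j$ in a series $v$, dots for derivatives in $\tau$, and $\partial:=r\partial_r$, so that $\partial\tau^j=-2j\tau^j$. On functions of $r$,
$$r^2\Delta_G=\mathcal B:=e^{-2b}\big(\partial^2+(q-1+\partial\ell-2\partial b)\,\partial\big).$$
By the formulas for warped products, the eigenvalues of $r^2\Ric_G$ in the three groups of directions are
\begin{align*}
\mathcal R^a&=-\mathcal Ba,\\
\mathcal R^b&=-e^{-2b}\big(d\,(\partial^2a+(\partial a-\partial b-1)\,\partial a)+q\,(\partial^2z+(1+\partial z)(\partial z-\partial b))\big),\\
\mathcal R^z&=(q-1+\varepsilon/q)\,e^{-2z}-\mathcal B(z+\ln r).
\end{align*}
Thus \eqref{FG} becomes
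\begin{gather}
(n-2)\dot v-2\tau\ddot v=-\dot\ell+2\tau\dot\ell\dot v+\Lambda^{-1}\mathcal R^v\quad\forall v\in\{a,b,z\},\label{ode1}\\
\ddot\ell=-d\dot a^2-\dot b^2-q\dot z^2.\label{ode2}
\end{gather}
Summing \eqref{ode1} with multiplicities at $\tau=0$ gives $\ell_1=\theta/(2(n-1))$.

For a series $\psi$ in $\tau$, the left-hand side of \eqref{GJ} is $\Lambda r^{-2}\mathcal L\psi$, where
$$\mathcal L\psi:=-2\tau\ddot\psi+(2k-2)\dot\psi-\dot\ell\big(\tfrac{n-2k}{2}\psi+2\tau\dot\psi\big)+\Lambda^{-1}\mathcal B\psi.$$
We have $\mathcal L\tau^i=2i(k-i)\tau^{i-1}-\lambda_i\tau^i+\sum_{j>i}e_{ij}\tau^j$ for some constants $e_{ij}$, with
$$\lambda_i:=\frac{n-2k+4i}{4(n-1)}\,\theta+\frac{2i(q-1-2i)}{\Lambda}.$$
Therefore, setting $\psi_0:=1$ and
\begin{equation}\label{rec}
\Psi_j:=\lambda_j\psi_j-\sum_{i<j}e_{ij}\psi_i\quad(0\le j<k),\qquad\psi_j:=\frac{\Psi_{j-1}}{2j(k-j)}\quad(1\le j<k),
\end{equation}
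we obtain
\begin{equation}\label{Qk}
\frac{n-2k}{2}\,r^{2k}Q_g^{(2k)}=\Lambda^k\,\Psi_{k-1}\prod_{j=1}^{k-1}2j(k-j).
\end{equation}

\smallskip\noindent
{\it The case $m=3$.} Here $n\ge7$, $q\ge5$, and only $k=3$ remains to be treated. We take $\Lambda=1$ and set
$$u:=\frac{\varepsilon}{2(n-1)(n-2)},\quad\nu:=\frac dq\in\Big[0,\frac{n-6}{5}\Big],\quad\text{and}\quad S:=n+4(n-1)\nu.$$
At $\tau=0$, \eqref{ode1} and \eqref{ode2} give
$$\ell_1=(n-2)u,\quad a_1=b_1=-u,\quad z_1=(1+2\nu)u,\quad\text{and}\quad2\ell_2=-Su^2.$$
It follows that
$$\mathcal R^a_1=-2(q-3)u,\quad\mathcal R^b_1=2du,\quad\text{and}\quad\mathcal R^z_1=2(q-4)\nu u-2\varepsilon z_1/q.$$
At the next order, we obtain $2(n-4)v_2=Su^2+2\ell_1v_1+\mathcal R^v_1$ and $3\ell_3=-2T$, where
\begin{align*}
T&:=da_1a_2+b_1b_2+qz_1z_2\\
&\phantom{:}=\frac{2(n-1)(q-4)\nu}{n-4}\,u^2-(n-2)\Big(\frac12+\frac{2(n-1)\nu(1+4\nu)}{n-4}\Big)u^3.
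\end{align*}
The definition of $\mathcal L$ now gives
$$e_{01}=\tfrac{n-6}{2}Su^2,\quad e_{02}=(n-6)T,\quad\text{and}\quad e_{12}=\tfrac{n-2}{2}Su^2+4(n+3-q)u.$$
We also have $\lambda_0=\frac{n-6}{2}\ell_1$, $\lambda_1=\frac{n-2}{2}\ell_1+2(q-3)$, and $\lambda_2=\frac{n+2}{2}\ell_1+4(q-5)$. Hence, by \eqref{rec} and \eqref{Qk},
\begin{align*}
r^6Q_g^{(6)}&=\ell_1\lambda_1\lambda_2-4\lambda_2Su^2-4\ell_1e_{12}-32T\\
&=8(n-2)(q-3)(q-5)\,u+\big(B_1+(q-5)B_2\big)u^2+(n-2)B_3\,u^3,
\end{align*}
where
\begin{align*}
B_1&:=2(n-2)^2(n-6)-\frac{64(n-1)\nu}{n-4},\\
B_2&:=(n-2)^2(3n-2)-32-\frac{64(n-1)(n-3)\nu}{n-4},\\
B_3&:=\frac{(n-2)(n+2)^2(n-6)}{4}-16n(n-1)\nu+\frac{64(n-1)\nu(1+4\nu)}{n-4}.
\end{align*}
Since $n\ge7$ and $\nu\le(n-6)/5$, we have
$$B_1\ge2(n-6)\big((n-2)^2-\tfrac{64}{5}\big)>0\quad\text{and}\quad B_2\ge(n-2)^2\big(3n-2-\tfrac{64}{5}\big)-32>0.$$
On the same range of $\nu$,
$$\frac{\partial B_3}{\partial\nu}\le-\frac{16(n-1)(5n^2-52n+172)}{5(n-4)}<0.$$
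Evaluating $B_3$ at $\nu=(n-6)/5$, we then obtain
$$B_3\ge\frac{(n-6)^2\big(n(5n-22)^2+520n-944\big)}{100(n-4)}>0.$$
This proves \eqref{goal} for $k=3$.

\smallskip\noindent
{\it The case $m\ge4$.} We assume that $n\ge4m$ and take $\Lambda:=q+\varepsilon$, so that $0<\theta<1$ and $q/\Lambda=1-\theta$. In what follows, the constants implied by $O(\cdot)$ depend only on $m$. We claim that, for $1\le j\le m-1$,
\begin{equation}\label{bounds}
a_j=O\Big(\frac{\theta}{n^2}\Big),\quad b_j=O\Big(\frac{\theta}{qn}\Big),\quad z_j=O\Big(\frac{\theta}{qn}\Big),\quad\text{and}\quad\ell_{j+1}=O\Big(\frac{\theta^2}{n^2}\Big).
\end{equation}
By \eqref{ode2}, the last estimate follows from the first three at the orders up to $j$. Assume that \eqref{bounds} holds at all orders up to $j$, where $0\le j\le m-2$. Then, up to order $j$, the coefficients of $\dot\ell$, $\tau\dot\ell\dot v$, $\mathcal R^a$, and $\mathcal R^b$ are $O(\theta/n)$, and those of $\mathcal R^z$ are $O(\varepsilon/q+\theta/n)$. The coefficient of $\tau^j$ in the right-hand side of \eqref{ode1} is therefore $O(\theta/n)$ for $v=a$ and $O(\theta/q)$ for $v\in\{b,z\}$. In the left-hand side, it is $(j+1)(n-2-2j)v_{j+1}$, and $n-2-2j\ge n/2$. This proves \eqref{bounds} by induction.

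Let $k\le m$. Since $\mathcal B1=0$, it follows from \eqref{bounds} that, for $i<j<k$,
$$e_{0j}=O(\theta^2/n)\quad\text{and}\quad e_{ij}=O(\theta/n)\ \text{ if }i\ge1.$$
Moreover, $\lambda_0=O(\theta)$ and $\lambda_i=O(1)$. Thus \eqref{rec} gives $\psi_j=O(\theta)$ for $j\ge1$, and then $\Psi_j=\lambda_j\psi_j+O(\theta^2/n)$ for all $j<k$. By \eqref{Qk}, we obtain
$$\frac{n-2k}{2}\,r^{2k}Q_g^{(2k)}=\Lambda^k\big(\lambda_0\dotsm\lambda_{k-1}+O(\theta^2/n)\big).$$
Since $q\ge2k-1$ and $n\ge4k$, we have $\lambda_i\ge\theta/8$ for all $i<k$. If $1\le i\le k-2$, then $q-1-2i\ge1$, hence $q-1-2i\ge q/(2i+2)$, and so
$$\lambda_i\ge\frac\theta8+\frac{1-\theta}{2}\ge\frac18.$$
Therefore, $\lambda_0\dotsm\lambda_{k-1}\ge8^{-k}\theta^2$. If $n$ is larger than a constant depending only on $m$, we conclude that
$$(n-2k)\,r^{2k}Q_g^{(2k)}\ge8^{-k}\varepsilon^2(q+\varepsilon)^{k-2},$$
which implies \eqref{goal}. This completes the proof of Proposition~\ref{Pr1}.
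\end{proof}

\section{Proof of Theorem~\ref{Th1}}\label{Sec3}

The value of $Q_g^{(2k)}$ at a point is a smooth function of the $2k$-jet of $g$ at this point, and $Q_{\lambda^2g}^{(2k)}=\lambda^{-2k}Q_g^{(2k)}$ for every constant $\lambda>0$. Consequently, a metric satisfies (P$_m$) at a point if, after rescaling, it is sufficiently $C^{2m}$-close near this point to a member of a fixed compact family of metrics satisfying (P$_m$). We use this fact several times below.

\smallskip
We also need the linearization of $Q^{(2k)}$ at a flat metric. This curvature is a linear combination of complete contractions of covariant derivatives of the curvature tensor. By the Bianchi identities, its part which is linear in the curvature is a multiple of $\Delta^{k-1}R$. Testing on conformally Euclidean metrics identifies this part as $(-\Delta)^{k-1}R/(2(n-1))$. The scalar curvature of $|dy|^2+dr^2+f(r)^2g_{\S^q}$ is
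$$-2q\,\frac{f''}{f}+q(q-1)\,\frac{1-(f')^2}{f^2}.$$
Using \eqref{Lap}, we deduce that for $\beta\in\R$, the derivative at $t=0$ of the curvature $Q^{(2k)}$ of the metric $g_1-t\,r^{2+\beta}g_{\S^q}$ is
\begin{equation}\label{lin}
\frac{q(1+\beta)(q-1+\beta)}{2(n-1)}\,r^{\beta-2k}\prod_{j=1}^{k-1}(2j-\beta)(q-1-2j+\beta).
\end{equation}
For $\beta=1/2$ and $q\ge2k-1$, this is positive. For $\beta=0$ and $q=2k-1\ge3$, it vanishes, which is the reason for the term $\sqrt r$ in Step~1 below.

\begin{proof}[Proof of Theorem~\ref{Th1}]
Let $n_m$ be as in Proposition~\ref{Pr1}. Let $\Sigma\cong\S^d$ be the surgery sphere, so that $q=n-d-1\ge2m-1$, and let $g_\Sigma$ be its induced metric. Up to homotopy, we may assume that the framing of the normal bundle is orthonormal. The normal exponential map then identifies a neighborhood of $\Sigma$ with $\Sigma\times B(0,r_0)$, where $B(0,r_0)\subset\R^{q+1}$ and $r_0$ is as small as we wish. Along $\Sigma\times\{0\}$, we have $g=g_\Sigma+|dx|^2$. We set $r:=|x|$ and $h:=|dx|^2-dr^2=r^2g_{\S^q}$.

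\smallskip\noindent
{\it Step 1: creating a conical singularity along $\Sigma$.} For small $t\ge0$, we consider the metric $g^t:=g-t(1+\sqrt r)\,h$ on $\{0<r<r_0\}$. For $1\le k\le m$, $y\in\Sigma$, $\xi\in\S^q$, and small $s>0$, we define
$$F_k(s,t):=s^{4k}Q_{g^t}^{(2k)}(y,s^2\xi),$$
omitting the dependence on $(y,\xi)$ from the notation. In local coordinates on $\Sigma$, we pull back $g^t$ by $(y',x)\mapsto(y+s^2y',s^2x)$ and divide by $s^4$. Near the point $(0,\xi)$, the coefficients of the resulting metric are
$$g_{ij}(y+s^2y',s^2x)-t\big(1+s|x|^{1/2}\big)h_{ij}(x),$$
and $F_k(s,t)$ is its curvature $Q^{(2k)}$ at $(0,\xi)$. These coefficients are smooth in $(s,t,y,\xi)$ up to $s=0$, and so the same is true of $F_k$. Moreover, the first term differs by $O(s^2)$ from the flat metric $g_{ij}(y,0)$. We deduce the following three facts:
\begin{itemize}
\item $F_k(s,0)=s^{4k}Q_g^{(2k)}(y,s^2\xi)>0$ for $s>0$, and $F_k(0,0)=0$.
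\item $F_k(0,t)$ is the curvature $Q^{(2k)}$ of $g_{\sqrt{1-t}}$ at $r=1$, which is nonnegative by Proposition~\ref{Pr1}.
\item $\partial_s\partial_tF_k(0,0)$ is the value of \eqref{lin} at $r=1$ for $\beta=1/2$, which is positive.
\end{itemize}
By compactness of $\Sigma\times\S^q$, there exist $s_0\in(0,\sqrt{r_0})$ and $t_0>0$ such that $\partial_s\partial_tF_k>0$ on $[0,s_0]\times[0,t_0]$ for all $y$, $\xi$, and $k\le m$. Hence
$$F_k(s,t)=F_k(s,0)+F_k(0,t)+\int_0^s\!\!\int_0^t\partial_s\partial_tF_k>0\quad\forall(s,t)\in(0,s_0]\times[0,t_0].$$
Let $\chi$ be a smooth cutoff function such that $\chi(r)=1$ for $r\le s_0^2/2$ and $\chi(r)=0$ for $r\ge s_0^2$. We now fix $t\in(0,t_0]$ so small that the metric
$$\widehat g:=g-t\chi(r)(1+\sqrt r)\,h$$
satisfies (P$_m$) on the compact region $\{s_0^2/2\le r\le s_0^2\}$. Then $\widehat g$ satisfies (P$_m$) on all of $M\setminus\Sigma$. Its blow-ups at the points of $\Sigma$ converge smoothly away from $r=0$, and uniformly along $\Sigma$, to the cone $g_{\kappa_0}$, where $\kappa_0:=\sqrt{1-t}\in(0,1)$.

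\smallskip\noindent
{\it Step 2: a model neck.} We claim that there exist $r_1>1$ and a smooth function $f:\R\to(0,\infty)$, constant for $r\le1$ and equal to $\kappa_0r$ for $r\ge r_1$, such that the metric
$$g_f:=|dy|^2+dr^2+f(r)^2g_{\S^q}$$
satisfies (P$_m$). Let $\phi$ be a smooth positive function such that $\phi(r)=1$ for $r\le1$ and $\phi(r)=r$ for $r\ge2$. For $r\le3$, we set $f:=\kappa_1\phi$, where $\kappa_1\in(0,\kappa_0)$. As $\kappa_1\to0$, the metrics $f(r_*)^{-2}g_f$ converge to $g_{\rm cyl}$ around $r=r_*$, uniformly in $r_*\le3$. By Proposition~\ref{Pr1}, we can thus fix $\kappa_1$ so that (P$_m$) holds for $r\le3$.

Now let $\bar\kappa:\R\to[\kappa_1,\kappa_0]$ be smooth, equal to $\kappa_1$ on $(-\infty,0]$ and to $\kappa_0$ on $[1,\infty)$. For $r\ge3$, we set
$$f(r):=r\,\bar\kappa\big(\eta\ln(r/3)\big),\quad\text{where }\eta>0.$$
As $\eta\to0$, the metric $r_*^{-2}g_f$ around $r=r_*$ becomes close to the cone $g_\kappa$ around $r=1$, with $\kappa=f(r_*)/r_*$, uniformly in $r_*\ge3$. Since $[\kappa_1,\kappa_0]$ is a compact subset of $(0,1)$, Proposition~\ref{Pr1} gives the claim for small $\eta$.

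\smallskip\noindent
{\it Step 3: gluing.} Let $\zeta$ be a smooth cutoff function such that $\zeta(r)=1$ for $r\le r_1$ and $\zeta(r)=0$ for $r\ge2r_1$. For small $\delta>0$, we define on $M\setminus\{r<\delta/2\}$ the metric
$$\widetilde g_\delta:=\zeta(r/\delta)\big(g_\Sigma+dr^2+\delta^2f(r/\delta)^2g_{\S^q}\big)+\big(1-\zeta(r/\delta)\big)\,\widehat g.$$
It equals $\widehat g$ outside $\{r\le2r_1\delta\}$. On $\{\delta/2\le r\le2r_1\delta\}$, the rescaled metrics $\delta^{-2}\widetilde g_\delta$ converge smoothly to $g_f$ as $\delta\to0$, uniformly along $\Sigma$. Indeed, on the transition region, both metrics in the interpolation converge to $g_{\kappa_0}$. Hence $\widetilde g_\delta$ satisfies (P$_m$) for small $\delta$.

Near its boundary, $\widetilde g_\delta$ is the product $g_\Sigma+dr^2+\delta^2f(0)^2g_{\S^q}$. Let $g_D$ be a metric on $D^{d+1}$, independent of $\delta$, which is equal to the product $g_\Sigma+dr^2$ near the boundary. We attach $D^{d+1}\times\S^q$ equipped with $g_D+\delta^2f(0)^2g_{\S^q}$. After division by $\delta^2f(0)^2$, this metric converges to $g_{\rm cyl}$ around every point, uniformly, and so it satisfies (P$_m$) for small $\delta$. We have obtained a smooth metric on $M'$ which satisfies (P$_m$) and equals $g$ outside $\{r<r_0\}$. This completes the proof of Theorem~\ref{Th1}.
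\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor}]
The round sphere satisfies (P$_m$). Given a finite presentation, we perform on $\S^n$ one orientable surgery on $\S^0$ for each generator. We then perform one surgery on a circle for each relation. These circles can be chosen embedded and disjoint, and their normal bundles are trivial by orientability. All the surgeries have codimension at least $n-1\ge2m$, and so Theorem~\ref{Th1} applies.
\end{proof}

\section{Proof of Theorem~\ref{Th2}}\label{Sec4}

We call {\it Einstein bundle} a closed manifold which is the total space of a fiber bundle whose fiber is a closed Einstein manifold of positive scalar curvature and dimension at least $3$, and whose structure group acts by isometries. The base may be a point. The product of an Einstein bundle with any closed manifold is an Einstein bundle. So is every product of complex projective spaces of total real dimension at least $4$.

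\begin{lemma}\label{Lem1}
Every Einstein bundle of dimension $n\ge5$ carries a metric satisfying {\rm(P$_2$)}.
\end{lemma}

\begin{proof}
Let $F$ be the fiber and $q\ge3$ its dimension. We choose a metric on the base and a connection, and we consider the associated submersion metric with fibers scaled by $\delta>0$. After division by $\delta^2$, these metrics converge smoothly to $\R^{n-q}\times F$ around every point as $\delta\to0$, uniformly. The limit has constant scalar curvature $R>0$ and satisfies $|\Ric|^2=R^2/q$. By \eqref{Q4} and \eqref{gamma}, its curvature $Q^{(4)}=\gamma_{n,q}R^2$ is positive.
\end{proof}

We now recall the facts from bordism theory that we need. For a space $X$, let $T_j(X)\subset\Omega_j^{\spin}(X)$ be the subgroup of classes $[N\to N_0\to X]$, where $N\to N_0$ is an $\HP^2$-bundle with structure group $PSp(3)$ over a closed spin manifold. We use the following two theorems:
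\begin{itemize}
\item[(S1)] (Stolz~\cite{S1}, Kreck and Stolz~\cite{KS}) The kernel of $\alpha:\Omega_j^{\spin}\to KO_j(\mathrm{pt})$ is $T_j(\mathrm{pt})$.
\item[(S2)] (Stolz~\cite{S2}) For every finite complex $X$, every element of the kernel of $\Omega_j^{\spin}(X)\to ko_j(X)$ has an odd multiple in $T_j(X)$.
\end{itemize}

We regard a spin$^c$ structure on a manifold $Y$ as a complex line bundle $L$, called its determinant, together with a spin structure on $TY\oplus L$. We set
$$\ind(Y):=\int_Ye^{c_1(L)/2}\widehat A(Y)\in\Z,$$
which is zero in odd dimensions. If $N$ is a spin manifold with a line bundle $L$, then the zero set $\mathcal D(N)$ of a transverse section of $L$ is a spin$^c$ manifold with determinant $L$. Since $\CP^\infty$ is the Thom space of the universal line bundle, the Pontryagin--Thom construction (see~\cite{St}) gives the exact sequence
\begin{equation}\label{Smith}
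0\longrightarrow\Omega_{j+2}^{\spin}(X)\longrightarrow\Omega_{j+2}^{\spin}(\CP^\infty\times X)\overset{\mathcal D}{\longrightarrow}\Omega_j^{\spinc}(X)\longrightarrow0.
\end{equation}
Comparing the classes $\widehat A$ of $N$ and $\mathcal D(N)$, we obtain
\begin{equation}\label{ind}
\ind\mathcal D(N)=\int_N\big(e^{c_1(L)}-1\big)\widehat A(N).
\end{equation}
In the same way, $\CP^\infty/\CP^2$ is the Thom space of three copies of the universal line bundle, and two copies of a line bundle have a canonical spin structure. The pair $(\CP^\infty,\CP^2)$ thus gives the exact sequence
\begin{equation}\label{Smith2}
\widetilde\Omega_{j+2}^{\spin}(\CP^2)\overset{\mathcal D}{\longrightarrow}\Omega_j^{\spinc}\overset{\mathcal D'}{\longrightarrow}\Omega_{j-4}^{\spinc},
\end{equation}
where $\mathcal D'(Y)$ is the zero set of a transverse section of $L\oplus L$.

\smallskip
For a complex vector bundle $V$, let $\P(V)$ be its bundle of lines and $H$ the dual of the tautological line bundle on $\P(V)$. We consider two families of spin$^c$ manifolds:
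\begin{itemize}
\item[(I)] The manifolds $\mathcal D(N)$, where $N$ is an $\HP^2$-bundle as in the definition of $T_{j+2}(\CP^\infty)$. Taking the section to be pulled back from the base, we see that $\mathcal D(N)$ is again an $\HP^2$-bundle.
\item[(II)] The $\CP^2$-bundles $Y_Z:=\P(L^{-1}\oplus\C^2)\to Z$ with determinant $H$, where $Z$ is a closed spin$^c$ manifold with determinant $L$.
\end{itemize}
Let us check that (II) makes sense. The vertical tangent bundle of $Y_Z$ has first Chern class $3c_1(H)-c_1(L)$, and so $TY_Z\oplus H$ is spin. The two coordinates of $\C^2$ define a transverse section of $H\oplus H$ which vanishes on $\P(L^{-1})=Z$, where $H=L$. Restriction to $Z$ is an isomorphism on $H^1(\,\cdot\,;\Z/2)$. We can therefore choose the spin$^c$ structure of $Y_Z$ so that $\mathcal D'(Y_Z)=Z$. Moreover, the Dirac operator along the fibers of $Y_Z$ is the Dolbeault operator twisted by $\mathcal O(-1)$. Since $\mathcal O(-1)$ has no cohomology on $\CP^2$, we have $\ind(Y_Z)=0$.

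\begin{lemma}\label{Lem2}
Every class of index zero in $\Omega_j^{\spinc}$ is the sum of a class of type {\rm(I)} and of an integral combination of classes of type {\rm(II)}. The bases $Z$ of the latter can be taken in any set of generators of $\Omega_{j-4}^{\spinc}$.
\end{lemma}

\begin{proof}
After subtracting classes of type (II), we may assume that the given class lies in the kernel of $\mathcal D'$. By \eqref{Smith2}, it is then equal to $\mathcal D(N)$ for some $N\in\widetilde\Omega_{j+2}^{\spin}(\CP^2)$ such that $\ind\mathcal D(N)=0$. It suffices to show that $T_{j+2}(\CP^2)$ contains both $2^iN$ for some $i\ge0$ and an odd multiple of $N$.

Let $A_1:=\CP^1$ and $A_2:=\CP^1\times\CP^1$, equipped with the line bundles $\mathcal O(1)$ and $\mathcal O(1,1)$. These bundles are induced by maps to $\CP^2$, and the images of the fundamental classes form a basis of $\widetilde H_*(\CP^2;\Z[\frac12])$. Hence $\widetilde\Omega_*^{\spin}(\CP^2)[\frac12]$ is a free module over $\Omega_*^{\spin}[\frac12]$ with basis $A_1,A_2$. This ring vanishes in the degrees not divisible by $4$. Therefore, for some $i$, either $2^iN=0$ or $2^iN=N'\times A_l$, where $l\in\{1,2\}$ and $N'$ is a spin manifold of dimension divisible by $4$. By \eqref{ind},
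\begin{equation}\label{indA}
\ind\mathcal D(N'\times A_l)=\int_{N'}\widehat A(N').
\end{equation}
This number is zero, and so $\alpha(N')=0$. By (S1), we obtain $2^iN\in T_{j+2}(\CP^2)$.

Next, Wood's equivalence $ko\wedge\CP^2\simeq\Sigma^2ku$ shows that $\widetilde{ko}_{j+2}(\CP^2)$ is zero for odd $j$ and infinite cyclic for even $j\ge0$. By \eqref{ind}, the homomorphism $\ind\circ\,\mathcal D$ factors through this group. For even $j$, it is nonzero, as we see by taking a power of the K3 surface for $N'$ in \eqref{indA}. Thus $N$ maps to zero in $ko_{j+2}(\CP^2)$ in all cases. By (S2), an odd multiple of $N$ lies in $T_{j+2}(\CP^2)$.
\end{proof}

In particular, $\Omega_0^{\spinc}$ is generated by a point, $\Omega_1^{\spinc}=0$, and $\Omega_2^{\spinc}$ is generated by $\CP^1$. For $s\ge0$, we let $X_s:=(\CP^\infty)^s$.

\begin{proposition}\label{Pr2}
For all $n\ge5$ and $s\ge0$, the following groups are generated by Einstein bundles:
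\begin{itemize}
\item[(a)] the group $\Omega_n^{\spinc}(X_s)$,
\item[(b)] the kernel of the map $\Omega_n^{\spin}(X_s)\to KO_n(\mathrm{pt})$, $[N\to X_s]\mapsto\alpha(N)$.
\end{itemize}
If $n=6$, then the generators can be chosen among products of complex projective spaces and $\CP^2$-bundles over $\CP^1$.
\end{proposition}

\begin{proof}
For a multi-index $I=(i_1,\dotsc,i_s)$, let $\CP^I:=\CP^{i_1}\times\dotsb\times\CP^{i_s}\subset X_s$. We give $\CP^i$ the spin$^c$ structure whose determinant is $H$ if $i$ is even and is trivial if $i$ is odd. The fundamental classes of the manifolds $\CP^I$ form a basis of $H_*(X_s;\Z)$, and so the Atiyah--Hirzebruch spectral sequence shows that these manifolds generate $\Omega_*^{\spinc}(X_s)$ as a module over $\Omega_*^{\spinc}$. For each $k\ge0$, let $Y_k$ be any spin$^c$ manifold of dimension $2k$ and index $1$. By Lemma~\ref{Lem2}, the group $\Omega_*^{\spinc}(X_s)$ is generated by the products
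\begin{equation}\label{gen}
Y\times\CP^I,\quad\text{where $Y$ is of type (I), of type (II), or one of the $Y_k$.}
\end{equation}

For (a), we take $Y_k=\CP^k$ with the spin$^c$ structure given by its complex structure. Its index is the Todd genus, which is $1$. Then all the products \eqref{gen} of dimension $n$ are Einstein bundles.

For (b), we first make an observation. Let $Y=\P(V)\to Z$, where $V$ has rank at least $2$, be a spin$^c$ manifold whose determinant is $H\otimes L_0$ for some line bundle $L_0$ on $Z$. Then $Y$ is the zero set of a transverse section of $H\otimes L_0$ on $N:=\P(V\oplus L_0)$. The pair $(N,Y)$ is $3$-connected. Hence the spin structure of $TY\oplus(H\otimes L_0)=TN|_Y$ extends to $N$, and so does every map from $Y$ to $X_s$. Therefore, $Y=\mathcal D(N)$, and $N$ is an Einstein bundle.

We also let $N_k:=\CP^{k+1}$ if $k$ is even and $N_k:=\CP^k\times\CP^1$ if $k$ is odd. These manifolds are spin. We equip them with the square root of the anticanonical bundle. By \eqref{ind}, the index of $\mathcal D(N_k)$ is the Todd genus of $N_k$ minus its $\widehat A$-genus, that is, $1$. We may thus take $Y_k=\mathcal D(N_k)$ in \eqref{gen}.

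We now prove (b) by induction on $s$. The case $s=0$ is (S1). Let $s\ge1$. We claim that each generator $Y\times\CP^I$ of $\Omega_{n-2}^{\spinc}(X_{s-1})$ is the image by $\mathcal D$ of an Einstein bundle in $\Omega_n^{\spin}(X_s)$. If $I$ has an even positive entry $i$, then this generator is a trivial $\CP^i$-bundle to which our observation applies. Otherwise, $\CP^I$ is spin with trivial determinant. In this case, we write $Y=\mathcal D(N)$, where $N$ is an $\HP^2$-bundle, the $\CP^3$-bundle given by our observation, or one of the $N_k$. Then $Y\times\CP^I=\mathcal D(N\times\CP^I)$, and $N\times\CP^I$ is an Einstein bundle. This proves the claim.

By \eqref{Smith}, every class in $\Omega_n^{\spin}(X_s)$ is therefore the sum of a combination of Einstein bundles and of a class in $\Omega_n^{\spin}(X_{s-1})$. Einstein bundles carry metrics of positive scalar curvature, and so their $\alpha$-invariants vanish~\cite{Hi}. If the given class has $\alpha=0$, then the induction hypothesis applies to the remainder. This proves (b).

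Finally, if $n=6$, then no $\HP^2$-bundle occurs, and the bases $Z$ in (II) can be taken to be a point or $\CP^1$. The generators obtained above are then of the stated form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}]
The implication (i)$\Rightarrow$(ii) is the theorem of Gursky and Malchiodi~\cite{GM}, (ii)$\Rightarrow$(iii) is trivial, and (iii)$\Rightarrow$(iv) is the theorem of Lichnerowicz and Hitchin~\cite{Hi}. We assume (iv) and prove (i). By Theorem~\ref{Th1}, surgeries of codimension at least $4$, and in particular connected sums, preserve the existence of a metric satisfying (P$_2$).

\smallskip
If $n=5$, then by Barden's classification~\cite{Ba}, $M$ is $\S^5$ or a connected sum of linear $\S^3$-bundles over $\S^2$. We conclude by Lemma~\ref{Lem1}.

\smallskip
Now let $n\ge6$, and let $x_1,\dotsc,x_s$ be a basis of $H^2(M;\Z)$. Since $H_2(M;\Z)$ is free, $w_2(M)$ is the reduction of an integral class. If $M$ is not spin, we can thus choose the basis so that $w_2(M)\equiv x_1\pmod2$. We set
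$$B:=\begin{cases}B\mathrm{Spin}\times X_s&\text{if $M$ is spin}\\B\mathrm{Spin}^c\times X_{s-1}&\text{if $M$ is not spin.}\end{cases}$$
The classes $x_i$ define a $B$-structure on $M$, where $x_1$ is the first Chern class of the determinant in the second case. The map $M\to B$ is an isomorphism on $\pi_1$ and $\pi_2$, and $\pi_3(B)=0$. Hence this map is $3$-connected. By (iv) and Proposition~\ref{Pr2}, $M$ is $B$-bordant to a disjoint union $N$ of Einstein bundles, possibly empty. By Lemma~\ref{Lem1}, $N$ carries a metric satisfying (P$_2$).

\smallskip
Assume that $n\ge7$, and let $W$ be a $B$-bordism between $N$ and $M$. Since $\dim W\ge8$, we can make $W\to B$ $4$-connected by surgeries in the interior of $W$ (see Kreck~\cite[Proposition~4]{K}). The pair $(W,M)$ is then $3$-connected. By Wall's theorem~\cite[Theorem~3]{W2}, and since $3\le\dim W-4$, the bordism $W$ is obtained from $M\times[0,1]$ by attaching handles of index at least $4$. Read in the opposite direction, a handle of index $j\le n$ is a surgery of codimension $j$, and a handle of index $n+1$ adds a disjoint sphere. Thus $M$ is obtained from the union of $N$ and finitely many spheres by surgeries of codimension at least $4$, and (i) follows.

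\smallskip
It remains to consider $n=6$. We use the classification of Wall~\cite{W1} and Jupp~\cite{J}: a closed, oriented, simply connected smooth $6$-manifold with torsion-free homology is determined up to diffeomorphism by $b_3$ and by the group $H^2$ equipped with the triple cup product, the class $w_2$, and the linear form defined by $p_1$. By Poincar\'e duality, $M$ has torsion-free homology and $b_3(M)$ is even.

We choose the components of $N$ as in the last assertion of Proposition~\ref{Pr2}. They are simply connected, with torsion-free homology concentrated in even degrees. Each of them carries classes $\bar x_1,\dotsc,\bar x_s$ such that $w_2=0$ if $M$ is spin and $w_2\equiv\bar x_1$ otherwise. For each $i\le s$, we add to $N$ a linear $\S^4$-bundle over $\S^2$, on which $\bar x_i$ is the pullback of the generator of $H^2(\S^2;\Z)$ and the other classes $\bar x_j$ vanish. We take the nontrivial bundle if $M$ is not spin and $i=1$, and the trivial one otherwise. We also add a copy of $\S^6$, and we let $N'$ be the connected sum of all these components. Then $N'$ carries a metric satisfying (P$_2$). The added components have zero characteristic numbers, and so
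\begin{equation}\label{num}
\int_{N'}\bar x_i\bar x_j\bar x_k=\int_Mx_ix_jx_k\quad\text{and}\quad\int_{N'}p_1(N')\,\bar x_i=\int_Mp_1(M)\,x_i
\end{equation}
for all $i,j,k$. Moreover, $(\bar x_1,\dotsc,\bar x_s):H_2(N';\Z)\to\Z^s$ is onto. Let $K$ be its kernel.

We represent a basis of $K$ by disjoint embedded $2$-spheres. Their normal bundles are trivial because $w_2(N')$ vanishes on $K$. Let $N''$ be the result of surgery on these spheres. These surgeries have codimension $4$, and so $N''$ carries a metric satisfying (P$_2$). Up to homotopy, their trace is obtained from $N'$ by attaching $3$-cells and from $N''$ by attaching $4$-cells. Hence $N''$ is simply connected, and $H_2(N'';\Z)\cong H_2(N';\Z)/K\cong\Z^s$. The classes $\bar x_i$ extend to the trace and restrict to a basis of $H^2(N'';\Z)$. The formula for $w_2$ extends as well, since $H^2(\,\cdot\,;\Z/2)$ of the trace injects into that of $N'$. It follows that \eqref{num} and the formula for $w_2$ hold on $N''$. Each surgery lowers the Euler characteristic by $2$, and so $\chi(N'')=2+2s$, which means that $b_3(N'')=0$.

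By the classification of Wall and Jupp, $M$ is diffeomorphic to the connected sum of $N''$ with $b_3(M)/2$ copies of $\S^3\times\S^3$. Since $\S^3\times\S^3$ is an Einstein bundle, $M$ carries a metric satisfying (P$_2$). This completes the proof of Theorem~\ref{Th2}.
\end{proof}

\end{document}
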